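\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\ud}{\,\mathrm{d}}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\title{Weighted theory of twisted paraproducts on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{42B20, 42B15, 42B25}
\keywords{Twisted paraproduct, multi-parameter analysis, dyadic model operators, weighted estimates, variation norms}

\begin{document}

\begin{abstract}
We study multilinear operators in which a Mikhlin multiplier acts on a different variable of each function. We prove that they map $L^{p_1}\times\cdots\times L^{p_d}\to L^r$ whenever $1<p_j<\infty$ and $1/r=\sum_j 1/p_j$. The estimates hold for maximal truncations and with all $d$-parameter Muckenhoupt weights. For $d=2$ the operator is the twisted paraproduct, and we settle the range $r\ge2$ left open by Kova\v{c}. All values of $d$ are deduced from a new variational estimate for the bilinear dyadic model.
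\end{abstract}

\maketitle

\section{Introduction}
\subsection{Estimates for twisted singular integrals}
\subsubsection*{Bilinear theory}
The twisted paraproduct is the operator
$$
T(f_1,f_2)(x,y)=\operatorname{p.v.}\iint_{\R^2} f_1(x-s,y)f_2(x,y-t)K(s,t)\ud s\ud t,
$$
where $K$ is a smooth Calder\'on--Zygmund kernel. It arose as the unresolved case in the work of Demeter--Thiele \cite{DT} on the two-dimensional bilinear Hilbert transform. Each function is smoothed in only one variable, and so bilinear Calder\'on--Zygmund theory does not apply.

Kova\v{c} \cite{Ko} proved, with the help of the fibrewise decomposition of Bernicot \cite{Be}, that
$$
T\colon L^{p_1}\times L^{p_2}\to L^r,\qquad 1<p_1,p_2<\infty,\quad 1/r=1/p_1+1/p_2>1/2.
$$
He also gave counterexamples for $p_1=\infty$ and for $p_2=\infty$. The remaining exponents, those with $r\ge2$, were left open. The restriction comes from the method, which uses the Cauchy--Schwarz inequality and needs the dual function to be locally square integrable.

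\subsubsection*{Multilinear theory}
Let $d\ge2$ and $\R^n=\R^{n_1}\times\cdots\times\R^{n_d}$. Suppose that $m$ is smooth on $\R^n\setminus\{0\}$ and that $|\partial^\alpha m(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$. For Schwartz functions on $\R^n$ put
$$
T_m(f_1,\ldots,f_d)(x)=\int_{\R^n}m(\xi)\prod_{j=1}^d\mathcal F_jf_j(x_1,\ldots,x_{j-1},\xi_j,x_{j+1},\ldots,x_d)\,e^{2\pi ix\cdot\xi}\ud\xi,
$$
where $\mathcal F_j$ is the Fourier transform in the $j$th variable. The operator $T$ corresponds to $d=2$ and $m=\widehat K$.

The associated $(d+1)$-linear form is a singular Brascamp--Lieb form with cubical structure. For these, Durcik--Slav\'ikov\'a--Thiele \cite{DST} prove bounds when every exponent exceeds $2^{d-1}$. With only $d+1$ functions this is incompatible with the H\"older scaling as soon as $d\ge3$. We are not aware of earlier $L^p$ estimates for general $T_m$ in that case. See also Durcik--Roos \cite{DR} for a related conditional result. Weighted bounds for restricted classes of weights follow from the sparse estimates of Stip\v{c}i\'c \cite{St} and of \cite{DST}, under the same limitations on the exponents.

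\subsubsection*{Product space methodology}
Although the symbol $m$ has one-parameter homogeneity, we approach $T_m$ through the product space scheme of Li--Martikainen--Vuorinen \cite{LMV}. One writes the operator as an average of dyadic model operators over random grids. One then proves weighted bounds for the models, using that a product Muckenhoupt weight is a one-parameter weight on each fibre. Finally, extrapolation supplies the quasi--Banach exponents, for which the averaging cannot be used directly. The models in \cite{LMV} are shifts and paraproducts with cancellative Haar functions. Ours are of a different kind, and most of this paper is spent on estimating them.

\subsection{Boundedness properties of $T_m$}
Fix $\psi\in C_c^\infty(\R^n\setminus\{0\})$ with $\sum_{k\in\Z}\psi(2^{-k}\xi)=1$ for $\xi\ne0$. Set $m_k=m\,\psi(2^{-k}\cdot)$ and
$$
T_m^*(f_1,\ldots,f_d)=\sup_{s<t}\Big|\sum_{s\le k<t}T_{m_k}(f_1,\ldots,f_d)\Big|.
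$$
Dominated convergence gives $|T_m|\le T_m^*$. Below, $A_p$ is the Muckenhoupt class defined with products of cubes.

\begin{thm}\label{thm:main}
Let $d\ge2$, $1<p_1,\ldots,p_d<\infty$ and $1/r=\sum_j1/p_j$. Let $w_j\in A_{p_j}(\R^{n_1}\times\cdots\times\R^{n_d})$ and $w=\prod_jw_j^{r/p_j}$. Then
$$
\|T_m^*(f_1,\ldots,f_d)\|_{L^r(w)}\lesssim\prod_{j=1}^d\|f_j\|_{L^{p_j}(w_j)}.
$$
\end{thm}

The exponents $p_j=\infty$ cannot be included in general, by the examples in \cite{Ko}. The theorem says nothing about the more singular simplex Hilbert transforms. Unweighted bounds for those pass, in the Banach range, to odd homogeneous kernels by the method of rotations, but we use no such bounds.

\subsection{Variational estimates}
Let $E_k^j$ denote averaging in $x_j$ over dyadic cubes of side length $2^{-k}$. The bilinear model is
$$
\Pi_{s,t}(f_1,f_2)=\sum_{s\le k<t}(E_k^1f_1-E_s^1f_1)(E_{k+1}^2f_2-E_k^2f_2),
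$$
and its $\rho$-variation is
$$
V^\rho\Pi=\sup_{t_0<\cdots<t_L}\Big(\sum_{l}|\Pi_{t_l,t_{l+1}}|^\rho\Big)^{1/\rho}.
$$

\begin{thm}\label{thm:var}
Let $\rho>1$, $1<p_1,p_2<\infty$ and $1/r=1/p_1+1/p_2$. Let $w_j\in A_{p_j}(\R^{n_1}\times\R^{n_2})$ and $w=w_1^{r/p_1}w_2^{r/p_2}$. Then, uniformly over the dyadic grids,
$$
\|V^\rho\Pi(f_1,f_2)\|_{L^r(w)}\lesssim\|f_1\|_{L^{p_1}(w_1)}\|f_2\|_{L^{p_2}(w_2)}.
$$
\end{thm}

For ordinary paraproducts, estimates of this type are due to Do--Muscalu--Thiele \cite{DMT} and Kova\v{c}--Zorin-Kranich \cite{KZ}. Here the two martingales belong to different filtrations, and $\Pi$ is adapted to neither.

\subsubsection*{Proof strategy}
To pass $r=2$ we must test $\Pi$ against a set of small measure $\delta$. We use a version of the telescoping argument of \cite{Ko}, in a measure adapted to this set, and allow it to lose a large power of $\delta$. The resulting energy bound only serves to divide the scales into polynomially many blocks on which the errors are negligible. Putting the blocks back together costs an arbitrarily small power of their number. This last step is in the spirit of the Rademacher--Menshov theorem and of Macaev's theorem on triangular truncation, see \cite{GK}.

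The variational bound comes from iterating a similar division into blocks. Once it is known, the $d$-linear model is controlled pointwise by bilinear ones. For this we use the second order expansion from the theory of rough paths of Lyons \cite{Ly} and Gubinelli \cite{Gu}.

Section \ref{sec:def} collects notation and standard results. The local estimates are proved in Section \ref{sec:local}. Section \ref{sec:models} contains the weighted bounds for the models, including Theorem \ref{thm:var}. Theorem \ref{thm:main} is proved in Section \ref{sec:mult}.

\section{Basic definitions and results}\label{sec:def}
\subsection{Basic notation}
Implicit constants may depend on dimensions, exponents, the symbol bounds of $m$ and, monotonically, on the weight characteristics. They never depend on the grids or on the number of scales. We write $\langle f\rangle_Q=\fint_Qf$ and $\langle f\rangle_{p,Q}=\langle|f|^p\rangle_Q^{1/p}$. A dyadic cube has \emph{level} $k$ if its side length is $2^{-k}$. The Hardy--Littlewood maximal operator in $x_j$ is $M^j$.

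\subsection{Weights}
A weight belongs to $A_p=A_p(\R^{n_1}\times\cdots\times\R^{n_d})$ if
$$
\sup_R\langle w\rangle_R\langle w^{1-p'}\rangle_R^{p-1}<\infty,
$$
where $R$ runs over products of cubes. If some variables are frozen, the weight remains in $A_p$ in the other variables, uniformly almost everywhere. So the next lemma consists of one-parameter results applied on fibres.

\begin{lem}\label{lem:std}
Let $1<p<\infty$ and $w\in A_p$. The following operators are bounded on $L^p(w)$.
\begin{enumerate}
\item $M^j$ and its $\ell^2$-valued extension.
\item $f\mapsto(\sum_kE_k^j|E_{k+1}^jf-E_k^jf|^2)^{1/2}$.
\item For $q>2$, the $q$-variation of the sequence $(E_k^jf)_k$.
\item $f\mapsto(\sum_k|\varphi_k*_jf|^2)^{1/2}$ and $f\mapsto\sum_kc_k\,\varphi_k*_jf$. Here $*_j$ is convolution in $x_j$, $\varphi_k=2^{kn_j}\varphi(2^k\cdot)$, the sequence $|c_k|\le1$ is finitely supported, and $\varphi$ is Lipschitz with $\int\varphi=0$ and $|\varphi(z)|+|\nabla\varphi(z)|\le(1+|z|)^{-n_j-2}$.
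\end{enumerate}
\end{lem}

See \cite{Gr,Wi} for (1), (2) and (4). Part (3) is L\'epingle's inequality \cite{Le}, in the weighted form of \cite{ZK}. We also need the multilinear extrapolation theorem \cite{GM,Du}. Its proof relies only on weighted bounds for the maximal function, so it holds for product weights, as used in \cite{LMV}.

\begin{lem}\label{lem:extra}
Suppose that a family of tuples $(g,f_1,\ldots,f_l)$ satisfies
$$
\|g\|_{L^r(w)}\lesssim\prod_j\|f_j\|_{L^{p_j}(w_j)},\qquad 1/r=\sum_j1/p_j,\quad w=\prod_jw_j^{r/p_j},
$$
for one tuple $(p_j)\in(1,\infty)^l$ and all $w_j\in A_{p_j}$. Then this holds for every such tuple.
\end{lem}

\subsection{Sequences and variation}
An interval $B=[s,t]$ is a set of consecutive integers. Two intervals are \emph{non-overlapping} if they share at most an endpoint. For an array $\Xi=(\Xi_{s,t})$ let
$$
V^\rho(\Xi;B)=\sup\Big(\sum_i|\Xi_{s_i,t_i}|^\rho\Big)^{1/\rho},
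$$
with the supremum over finite families of non-overlapping intervals $[s_i,t_i]\subset B$. For a sequence $a$ we apply this to the array $a_t-a_s$. We drop $B$ when it is the whole index set.

Given two sequences, write $\Delta a_k=a_{k+1}-a_k$ and $\Pi_{s,t}=\Pi_{[s,t]}=\sum_{s\le k<t}(a_k-a_s)\Delta b_k$. Then $\Pi_{k,k+1}=0$ and
\begin{equation}\label{eq:chen}
\Pi_{s,t}-\Pi_{s,u}-\Pi_{u,t}=(a_u-a_s)(b_t-b_u),\qquad s\le u\le t.
\end{equation}
The next lemma is Young's argument \cite{Yo}.

\begin{lem}\label{lem:sew}
Let $\Omega\ge0$ be superadditive, meaning that $\Omega(s,u)+\Omega(u,t)\le\Omega(s,t)$. Suppose that $\theta>0$ and $|\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|\le C_0\Omega(s,t)^\theta$ for $s<u<t$. Then for $t_0<\cdots<t_L$ we have
$$
\Big|\Xi_{t_0,t_L}-\sum_{l<L}\Xi_{t_l,t_{l+1}}\Big|\le C_0\Omega(t_0,t_L)^\theta\sum_{l=1}^{L-1}(2/l)^\theta.
$$
\end{lem}
\begin{proof}
Consider a partition with $l$ interior points. The intervals $[t_{i-1},t_{i+1}]$ form two non-overlapping families, so $\Omega(t_{i-1},t_{i+1})\le2\Omega(t_0,t_L)/l$ for some $i$. Remove this $t_i$ and repeat.
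\end{proof}

For $q>2$ the function $(V^q(a;B)V^q(b;B))^{q/2}$ of $B$ is superadditive by Cauchy--Schwarz. With $\theta=2/q$ and $B=[t_0,t_L]$, the lemma and \eqref{eq:chen} give
\begin{equation}\label{eq:young}
\Big|\Pi_B-\sum_{l<L}\Pi_{t_l,t_{l+1}}\Big|\lesssim L^{1-2/q}\,V^q(a;B)V^q(b;B).
\end{equation}

\section{Local estimates for the bilinear model operator}\label{sec:local}
In this section $d=2$, points are written $(x,y)$, and functions are real-valued. A \emph{cube} is a product $I\times J$ of dyadic cubes of the same level, and $E_k=E_k^1E_k^2$. We work on a cube $Q_0=I_0\times J_0$ of level $0$, with levels $0\le k\le N$. The average over $Q_0$ is denoted by $\E$. By scaling, the results hold on any cube with its normalised measure.

A \emph{martingale pair} consists of sequences $a_k=E_k^1a_N$ and $b_k=E_k^2b_N$. For $B=[s,t]$ set
$$
S_B(a)^2=\sum_{s\le k<t}E_k^1|\Delta a_k|^2,\qquad S_B(b)^2=\sum_{s\le k<t}E_k^2|\Delta b_k|^2,
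$$
and $S=S_{[0,N]}$. Notice that $\sum_k|\Delta a_k|^2\le2^{n_1}S(a)^2$. We call the pair \emph{normalised} if $S(a)\le1$ and $S(b)\le1$ pointwise. In that case the inequalities of L\'epingle and Burkholder, applied on fibres, give
\begin{equation}\label{eq:lep}
\|V^qa\|_p+\|V^qb\|_p\lesssim_{p,q}1,\qquad p<\infty,\ q>2.
\end{equation}

A \emph{stopping set} assigns to each point a set $\{0,N\}\subset\calP\subset[0,N]$ in such a way that $\{k\in\calP\}$ is a union of level $k$ cubes. Its \emph{blocks} are the intervals between consecutive elements of $\calP$.

\subsection{Higher integrability}
\begin{prop}\label{prop:core}
Every normalised pair satisfies $\|\Pi_{0,N}\|_r\lesssim_r1$ for all $r<\infty$.
\end{prop}
\begin{proof}
Fix $p\ge2$. We show that
\begin{equation}\label{eq:goal}
|\E[W\Pi_{0,N}]|\lesssim\delta^{1-3/p}\qquad\text{if }0<\delta\le1,\quad\delta\le W\le2,\quad\E W\le2\delta.
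\end{equation}
This suffices. Indeed, let $H=\{\pm\Pi_{0,N}>\lambda\}$ have measure $\delta>0$. Applying \eqref{eq:goal} to $W=1_H+\delta$ and to $W=\delta$ gives $\lambda\delta\lesssim\delta^{1-3/p}$. Thus $\delta\lesssim\lambda^{-p/3}$, and $p$ is arbitrary.

Fix $W$ as in \eqref{eq:goal} and notice that $\|W\|_{p'}\lesssim\delta^{1-1/p}$. Write $D_l=E_l^2W$.

\subsubsection*{The energy estimate}
For $y,y'$ in the same level $l$ cube define
$$
K_l(x,y,y')=\frac{W(x,y)W(x,y')}{D_l(x,y)}\le\frac4\delta.
$$
Let $\E^l$ be the average over $(x,y)\in Q_0$ and over $y'$ in the level $l$ cube containing $y$. For $k<N$ put
$$
e_k(x,y)=\fint_J\fint_J\big|(E_{k+1}^1-E_k^1)K_{k+1}(x,z,z')\big|^2\ud z\ud z',
$$
where $J\ni y$ has level $k+1$. The function $e_k$ is constant on level $k+1$ cubes. We claim that
\begin{equation}\label{eq:energy}
\sum_{k<N}\E e_k\le32\delta^{-2}.
\end{equation}

Set $\calE(k,l)=\E^l|E_k^1K_l|^2$. Orthogonality in $x$ gives
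$$
\E e_k=\calE(k+1,k+1)-\calE(k,k+1).
$$
Expanding the square shows that $\calE(k,l)$ is the average of $G_l^2/(D_lD_l')$ over $(x,y)\in Q_0$ and over $x'$ in the level $k$ cube containing $x$. Here
$$
G_l=E_l^2\big(W(x,\cdot)W(x',\cdot)\big)(y),\qquad D_l=D_l(x,y),\qquad D_l'=D_l(x',y).
$$
For fixed $x,x'$ these are three martingales in $y$. With $h=G_k/(D_kD_k')\le2/\delta$ we have
$$
\frac{G_{k+1}^2}{D_{k+1}D_{k+1}'}\ge2hG_{k+1}-h^2D_{k+1}D_{k+1}'.
$$
The operator $E_k^2$ maps the right-hand side to $G_k^2/(D_kD_k')-h^2E_k^2(\Delta D_k\,\Delta D_k')$. Averaging and using Cauchy--Schwarz, we get
$$
\calE(k,k+1)\ge\calE(k,k)-4\delta^{-2}\E|\Delta D_k|^2.
$$
Therefore $\sum_k\E e_k\le\calE(N,N)+4\delta^{-2}\E W^2$, which proves \eqref{eq:energy}.

\subsubsection*{Division into blocks}
Let $\bar e_k=E_ke_k$, so that $e_k\le2^n\bar e_k$. Put $\tau_0=0$. Let $\tau_{l+1}$ be the first $k\in(\tau_l,N)$ with $\sum_{\tau_l<i\le k}\bar e_i>\delta^2$, or $N$ if there is none. These times form a stopping set $\calP$. By \eqref{eq:energy}, its number of blocks $L$ satisfies $\E L\lesssim\delta^{-4}$.

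Choose $q>2$ with $1-2/q=1/(2p)$, and let
$$
Z=L^{1-2/q}(V^qa+V^qb)^2.
$$
H\"older's inequality and \eqref{eq:lep} give
\begin{equation}\label{eq:Z}
\|Z\|_p\lesssim\delta^{-2/p},\qquad\E[WZ]\lesssim\delta^{1-3/p}.
\end{equation}

Define $u_k=a_k-a_{\tau_l}$ for $\tau_l\le k<\tau_{l+1}$, and $u_N=0$. Then $u_k$ vanishes where $k\in\calP$, and $E_k^1u_k=u_k$. Moreover, by the stopping rule and H\"older's inequality,
\begin{equation}\label{eq:small}
\sum_{k<N}\bar e_ku_k^2\le\delta^2\sum_{l<L}\max_{\tau_l\le k<\tau_{l+1}}u_k^2\le\delta^2Z.
\end{equation}
By \eqref{eq:young} we have $|\Pi_{0,N}-\sum_ku_k\Delta b_k|\lesssim Z$. In view of \eqref{eq:Z}, it remains to bound $\sum_k\E[Wu_k\Delta b_k]$.

\subsubsection*{Change of measure}
Write $\langle f,g\rangle_W=\E[Wfg]$, and let $\|\cdot\|_W$ be the associated norm. The operators $E_k^Wf=E_k^2(Wf)/D_k$ are the conditional expectations in $y$ for the measure with density $W$. Since $E_{k+1}^W\Delta b_k=\Delta b_k$ and $E_k^2\Delta b_k=0$, we have
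\begin{equation}\label{eq:split}
\langle u_k,\Delta b_k\rangle_W=\big\langle(E_{k+1}^W-E_k^W)u_k,\Delta b_k\big\rangle_W+\E\big[E_k^Wu_k\cdot\Delta D_k\,\Delta b_k\big].
\end{equation}

Let $U=\max_kE_k^W(V^qa)$, so that $|E_k^Wu_k|\le U$. Doob's inequality in $L^p(W)$, the bounds $\delta\le W\le2$ and \eqref{eq:lep} give $\|U\|_p\lesssim\delta^{-1/p}$. As $\sum_k|\Delta b_k|^2\lesssim1$, the last terms of \eqref{eq:split} contribute at most a constant times
$$
\|U\|_p\Big\|\Big(\sum_k|\Delta D_k|^2\Big)^{1/2}\Big\|_{p'}\lesssim\delta^{-1/p}\|W\|_{p'}\lesssim\delta^{1-2/p}.
$$
We also have $\sum_k\|\Delta b_k\|_W^2\lesssim\delta$. By Cauchy--Schwarz, \eqref{eq:goal} is now reduced to
\begin{equation}\label{eq:Sigma}
\Sigma:=\sum_{k<N}\big(\|E_{k+1}^Wu_k\|_W^2-\|E_k^Wu_k\|_W^2\big)\lesssim\delta^{1-3/p}.
\end{equation}

\subsubsection*{Telescoping}
Write $u_k+\Delta a_k=u_{k+1}+v_{k+1}$. The function $v_{k+1}$ is supported on $\{k+1\in\calP\}$, where it is the increment of $a$ over the block ending at $k+1$. Hence $\sum_kv_{k+1}^2\le Z$. The set $\{k+1\in\calP\}$ is a union of level $k+1$ cubes, so $E_{k+1}^Wu_{k+1}$ and $E_{k+1}^Wv_{k+1}$ have disjoint supports. Expanding $\|E_{k+1}^W(u_k+\Delta a_k)\|_W^2$ gives
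$$
\|E_{k+1}^Wu_k\|_W^2\le\|E_{k+1}^Wu_{k+1}\|_W^2+\|v_{k+1}\|_W^2+2|R_k|,
$$
where $R_k=\langle E_{k+1}^Wu_k,E_{k+1}^W\Delta a_k\rangle_W$. Since $u_N=0$, we obtain
$$
\Sigma\le\E[WZ]+2\sum_k|R_k|.
$$

By the definition of $K_{k+1}$,
$$
R_k=\E^{k+1}\big[u_k(x,y)\,\Delta a_k(x,y')\,K_{k+1}(x,y,y')\big].
$$
For fixed $y,y'$, the product of the first two factors lies in the range of $E_{k+1}^1-E_k^1$. We may thus replace $K_{k+1}$ by $(E_{k+1}^1-E_k^1)K_{k+1}$. Cauchy--Schwarz in $(y,y')$ gives
$$
|R_k|\le\E\big[e_k^{1/2}(E_{k+1}^2u_k^2)^{1/2}(E_{k+1}^2|\Delta a_k|^2)^{1/2}\big]\le\big(\E[e_ku_k^2]\big)^{1/2}\big(\E|\Delta a_k|^2\big)^{1/2}.
$$
Summing over $k$ and using \eqref{eq:small}, we get $\sum_k|R_k|\lesssim\delta(\E Z)^{1/2}$. Now \eqref{eq:Z} implies \eqref{eq:Sigma}.
\end{proof}

\subsection{Fibrewise truncation}
The value of $\Pi$ at a point depends only on the two sequences at that point. This lets us remove the normalisation at a small cost. The device is related to the fibrewise decomposition of \cite{Be}.

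\begin{lem}\label{lem:trunc}
Let $\calX(a,b)\ge0$ be a Borel function of the increments of two sequences, with $\calX(\alpha a,\beta b)=\alpha\beta\calX(a,b)$ for $\alpha,\beta\ge0$. Suppose that $\|\calX(a,b)\|_p\lesssim_p1$ for all normalised pairs and all $p<\infty$. Let $0<\epsilon<1$ and $\lambda(t)=\max(t^{1-\epsilon},t^{1+\epsilon})$. Then for every martingale pair there is a function $\Theta$ such that
$$
\calX(a,b)\le\Theta\,\lambda(S(a))\,\lambda(S(b)),\qquad\|\Theta\|_p\lesssim_{p,\epsilon}1\quad\text{for all }p<\infty.
$$
\end{lem}
\begin{proof}
For $i\in\Z$ let $a^{(i)}$ start at zero and have the increments $1_{\{S_{[0,k+1]}(a)\le2^i\}}\Delta a_k$. The indicator is invariant under $E_k^1$, so $a^{(i)}$ is a martingale in $x$. It satisfies $S(a^{(i)})\le2^i$, and it has the same increments as $a$ on $\{S(a)\le2^i\}$. Define $b^{(i)}$ in the same way and put
$$
\Theta=16\sum_{i,i'\in\Z}2^{-\epsilon(|i|+|i'|)}\calX(2^{-i}a^{(i)},2^{-i'}b^{(i')}).
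$$
The norm bound follows from the triangle inequality. Where $2^{i-1}<S(a)\le2^i$ we have $2^{i+\epsilon|i|}\le4\lambda(S(a))$, and similarly for $b$. So the pointwise bound follows from a single term of the sum. Where $S(a)S(b)=0$, we have $\calX(a,b)=0$.
\end{proof}

\subsection{The local variational estimate}
\begin{prop}\label{prop:locvar}
Every normalised pair satisfies $\|V^\rho\Pi\|_r\lesssim_{\rho,r}1$ for all $\rho>1$ and $r<\infty$.
\end{prop}
\begin{proof}
Set $\theta=1-1/(12r)$, $q=2/\theta$ and $K=4^{6r}$. We may assume that $r\ge2$ is so large that $3r(\theta-1/\rho)\ge2$. In particular, $\rho>q/2$.

\subsubsection*{Nested stopping sets}
Given $0<\eta\le1$, start from $\sigma_0=0$. Let $k_l$ be the first $k\in[\sigma_l,N)$ for which the average of $S_{[\sigma_l,k+1]}(a)^2$ over the level $k$ cube containing the point exceeds $\eta$. Then put $\sigma_{l+1}=k_l+1$. The process ends when there is no such $k$. Let $\calP(\eta)$ be the stopping set consisting of $0$, $N$ and all $k_l$ and $k_l+1$. We have
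$$
\eta\,\E\#\{k_l\}\le\E\sum_lS_{[\sigma_l,k_l+1]}(a)^2\le1.
$$
Define $\calP_0=\{0,N\}$ and $\calP_j=\calP_{j-1}\cup\calP(K^{-j})$. The number $L_j$ of blocks of $\calP_j$ satisfies $\E L_j\lesssim K^j$.

Call a block $B=[s,t]$ \emph{long} if $t\ge s+2$. On the other blocks $V^\rho(\Pi;B)=0$. For $j\ge1$, a long block $B$ of $\calP_j$ lies in a block $[\sigma_l,k_l]$ or $[\sigma_l,N]$ of $\calP(K^{-j})$. The stopping condition therefore failed at time $t-1$, and so $E_t[S_B(a)^2]\le2^nK^{-j}$. This bound is trivial for $j=0$.

The set where a given $B=[s,t]$ is a block is a union of level $t$ cubes. On each of them $S_B(a)$ depends only on $y$ and $S_B(b)$ only on $x$. Writing $\pi_B=S_B(a)S_B(b)$ and summing over the long blocks of $\calP_j$, we get
$$
\E\sum_B\pi_B^2\lesssim K^{-j}\,\E\sum_BS_B(b)^2\le K^{-j}.
$$
Let $\gamma_j$ be the maximum of $\pi_B$ over these blocks, or zero if there are none. Then
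\begin{equation}\label{eq:gamma}
\gamma_j\le1,\qquad\E\gamma_j^2\lesssim K^{-j}.
\end{equation}

\subsubsection*{Estimates on all blocks at once}
Let $s<N$ and let $Q\subset\{s\in\calP_j\}$ be a level $s$ cube. On $Q$, let $\tau$ be the next element of $\calP_j$. The stopped sequences $a_{\min(k,\tau)}$ and $b_{\min(k,\tau)}$, $k\ge s$, form a martingale pair on $Q$. By Proposition \ref{prop:core} and \eqref{eq:lep}, Lemma \ref{lem:trunc} applies to them with $\calX=|\Pi_{s,N}|+V^qa\,V^qb$ and $\epsilon=1-\theta$. It gives a function $\Theta_Q$ on $Q$. The measures of these cubes add up to $\E L_j$. Hence $\Theta_j=\max_Q1_Q\Theta_Q$ satisfies $\E\Theta_j^{12r}\lesssim K^j$ and
\begin{equation}\label{eq:blocks}
|\Pi_B|+V^q(a;B)V^q(b;B)\le\Theta_j\pi_B^\theta\qquad\text{for all blocks $B$ of }\calP_j.
\end{equation}

\subsubsection*{The recursion}
Define
$$
X_j=\Big(\sum_BV^\rho(\Pi;B)^\rho\Big)^{1/\rho},
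$$
where the sum is over the blocks of $\calP_j$. We need to bound $X_0$.

Let $[s,t]$ lie in a block $B$ of $\calP_j$. Let $s'$ and $t'$ be the first and last points of $\calP_{j+1}$ in $[s,t]$. If there are none, put $s'=t'=t$. Each of $[s,s']$ and $[t',t]$ lies in a block of $\calP_{j+1}$. By \eqref{eq:chen} and \eqref{eq:young},
$$
|\Pi_{s,t}|\le|\Pi_{s,s'}|+|\Pi_{t',t}|+\sum_{B'\subset[s,t]}|\Pi_{B'}|+CL_{j+1}^{1-\theta}V^q(a;[s,t])V^q(b;[s,t]),
$$
where $B'$ denotes blocks of $\calP_{j+1}$. Take the $\ell^\rho$ norm over non-overlapping intervals in $B$, using $\rho>q/2$ for the last term. Then take the $\ell^\rho$ norm over the long blocks $B$. This gives $X_j\le2X_{j+1}+C(\sum_By_B^\rho)^{1/\rho}$, where
$$
y_B=\sum_{B'\subset B}|\Pi_{B'}|+L_{j+1}^{1-\theta}V^q(a;B)V^q(b;B).
$$

By Cauchy--Schwarz, $\sum_{B'\subset B}\pi_{B'}\le\pi_B$ and $\sum_B\pi_B\le1$. Thus \eqref{eq:blocks} and H\"older's inequality give $y_B\le(\Theta_j+\Theta_{j+1})L_{j+1}^{1-\theta}\pi_B^\theta$, and consequently
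$$
X_j\le2X_{j+1}+C(\Theta_j+\Theta_{j+1})\,L_{j+1}^{1-\theta}\,\gamma_j^{\theta-1/\rho}.
$$
In the last term, the first two factors each have $L^{12r}$ norm $\lesssim K^{(j+1)/(12r)}$. By \eqref{eq:gamma} and the choice of $r$, the third has $L^{3r}$ norm $\lesssim K^{-j/(3r)}$. Therefore
$$
\|X_j\|_r\le2\|X_{j+1}\|_r+C4^{-j}.
$$
Finally, the trivial bound $X_j\le C_N\gamma_j$ and \eqref{eq:gamma} show that $2^j\|X_j\|_r\to0$. Iterating, we conclude that $\|X_0\|_r\lesssim\sum_j2^{-j}\lesssim1$.
\end{proof}

\section{Weighted bounds for the model operators}\label{sec:models}
\subsection{The bilinear model}
Let $w_1,w_2\in A_2(\R^{n_1}\times\R^{n_2})$ and $w=(w_1w_2)^{1/2}$. The following lemma is where the product structure of the weights is essential.

\begin{lem}\label{lem:gain}
There are $q_0>1$ and $q_-\in(1,2)$, depending only on the dimensions and the weight characteristics, with the following property. If $R=I\times J$ is a cube on which $f\ge0$ depends only on $y$ and $g\ge0$ only on $x$, then
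$$
\langle fgw\rangle_{q_0,R}\lesssim\langle fw_1^{1/2}\rangle_{q_-,R}\,\langle gw_2^{1/2}\rangle_{q_-,R}.
$$
\end{lem}
\begin{proof}
The reverse H\"older inequality and the $A_2$ condition give $q_+>2$ such that
$$
\langle w_1(\cdot,y)^{1/2}\rangle_{q_+,I}\lesssim\langle w_1(\cdot,y)^{1/2}\rangle_I
$$
for almost every $y$ and all $I$. The same holds for $w_2(x,\cdot)$. Choose $q_-\in(1,2)$ so that $1/q_0:=1/q_++1/q_-<1$.

Use normalised mixed norms on $R$, with the inner norm written last. The inequalities of H\"older and Minkowski give
\begin{align*}
\langle fgw\rangle_{q_0,R}&\le\|fw_1^{1/2}\|_{L_y^{q_-}L_x^{q_+}}\|gw_2^{1/2}\|_{L_y^{q_+}L_x^{q_-}}\\
&\le\|fw_1^{1/2}\|_{L_y^{q_-}L_x^{q_+}}\|gw_2^{1/2}\|_{L_x^{q_-}L_y^{q_+}}.
\end{align*}
Both $f$ and $g$ are now constant in the inner variable. So each inner exponent $q_+$ can be lowered to $q_-$ by the first display.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
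By Lemma \ref{lem:extra} it suffices to treat $p_1=p_2=2$. We may assume that $f_1,f_2$ are real-valued. By monotone convergence and scaling, we may restrict the levels to $[0,N]$.

Let $a_k=E_k^1f_1$ and $b_k=E_k^2f_2$, and let $M$ be the dyadic maximal operator over cubes. Put
$$
A=M\big(\max_k|a_k|+S(a)\big),\qquad\phi_1=Aw_1^{1/2},
$$
and define $\phi_2$ in the same way from $b$ and $w_2$. Lemma \ref{lem:std} and the boundedness of $M$ on $L^2(w_j)$ give $\|\phi_j\|_2\lesssim\|f_j\|_{L^2(w_j)}$.

\subsubsection*{Principal cubes}
We construct a family $\calS$, starting from all level $0$ cubes. The children of $Q\in\calS$ are the maximal cubes $R\subsetneq Q$ of level at most $N$ such that
$$
\langle\phi_j\rangle_{q_-,R}>4\langle\phi_j\rangle_{q_-,Q}\qquad\text{for $j=1$ or }j=2.
$$
They cover at most half of $Q$. For $Q\in\calS$ let $s_Q$ be its level. At a point of $Q$, let $\tau_Q$ be the level of the child containing the point, or $N$ if there is none. Write $B_Q=[s_Q,\tau_Q]$. The cubes of level $\tau_Q$ partition $Q$, and we call them leaves. Each leaf $R$ satisfies $\langle\phi_j\rangle_{q_-,R}\lesssim\langle\phi_j\rangle_{q_-,Q}$.

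On $Q$ define
$$
\alpha_Q=\langle S(a)\rangle_Q,\qquad F_Q=\alpha_Q+S_{B_Q}(a)+\max_{k\le\tau_Q}|a_k|,
$$
and define $\beta_Q$ and $G_Q$ in the same way from $b$. Then $F_Q\le2A$. On each leaf $F_Q$ depends only on $y$, and $G_Q$ only on $x$. Applying Lemma \ref{lem:gain} on the leaves, we find that
\begin{equation}\label{eq:leaves}
\langle F_QG_Qw\rangle_{q_0,Q}\lesssim\langle\phi_1\rangle_{q_-,Q}\langle\phi_2\rangle_{q_-,Q}.
\end{equation}

\subsubsection*{Summation}
At each point, the intervals $B_Q$ of the cubes $Q\in\calS$ containing it are non-overlapping and cover $[0,N]$. If $[s,t]\cap B_Q=[s',t']$, the part of the sum $\Pi_{s,t}$ coming from $s'\le k<t'$ is
$$
\Pi_{s',t'}+(a_{s'}-a_s)(b_{t'}-b_{s'}).
$$
The second term is at most $4F_QG_Q$ in absolute value. It vanishes unless $s<s_Q<t$, which happens for at most one interval of a non-overlapping family. Hence
$$
V^\rho\Pi\le\sum_{Q\in\calS}1_Q\big(V^\rho(\Pi;B_Q)+4F_QG_Q\big).
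$$

If $\alpha_Q\beta_Q=0$, then $V^\rho(\Pi;B_Q)=0$ on $Q$. Otherwise apply Lemma \ref{lem:trunc} on $Q$ to $a/\alpha_Q$ and $b/\beta_Q$, stopped at $\tau_Q$. We take $\calX=V^\rho\Pi$, which Proposition \ref{prop:locvar} allows, and $\epsilon=1/(3q_0')$. Since $\lambda(t)\le(1+t)^{1+\epsilon}$, we obtain
$$
V^\rho(\Pi;B_Q)\le\Theta\,\big(1+S(a)/\alpha_Q\big)^\epsilon\big(1+S(b)/\beta_Q\big)^\epsilon F_QG_Q.
$$
Each of the three factors in front of $F_QG_Q$ has a bounded $L^{3q_0'}$ average on $Q$. H\"older's inequality and \eqref{eq:leaves} now give
\begin{align*}
\int V^\rho\Pi\cdot w&\lesssim\sum_{Q\in\calS}|Q|\langle\phi_1\rangle_{q_-,Q}\langle\phi_2\rangle_{q_-,Q}\\
&\le2\int(M\phi_1^{q_-})^{1/q_-}(M\phi_2^{q_-})^{1/q_-}\lesssim\|\phi_1\|_2\|\phi_2\|_2.
\end{align*}
Here we used that the sets obtained by removing from each $Q$ its children are disjoint, and that $q_-<2$.
\end{proof}

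\subsection{The multilinear model}
We return to general $d\ge2$ and define
$$
U^*(f_1,\ldots,f_d)=\sup_{s<t}\Big|\sum_{s\le k<t}(E_{k+1}^df_d-E_k^df_d)\prod_{j<d}E_k^jf_j\Big|.
$$

\begin{prop}\label{prop:multi}
If $w_j\in A_d$ and $w=\prod_jw_j^{1/d}$, then
$$
\|U^*(f_1,\ldots,f_d)\|_{L^1(w)}\lesssim\prod_j\|f_j\|_{L^d(w_j)}.
$$
\end{prop}
\begin{proof}
Let $a_k^j=E_k^jf_j$ for $j<d$, and let $b_k=E_k^df_d$. Let $\Pi^j$ be the array formed from $a^j$ and $b$. With $q=5/2$ put
$$
\lambda_j=\sup_k|a_k^j|+V^qa^j,\qquad\mu_j=V^{q/2}\Pi^j\quad(j<d),\qquad\lambda_d=V^qb.
$$
We claim that
\begin{equation}\label{eq:pointwise}
U^*\lesssim\Gamma:=\prod_{l\le d}\lambda_l+\sum_{j<d}\mu_j\prod_{l<d,\,l\ne j}\lambda_l.
\end{equation}
This implies the proposition by H\"older's inequality. Indeed, Lemma \ref{lem:std} controls $\lambda_l$ in $L^d(w_l)$. Theorem \ref{thm:var}, used in $(x_j,x_d)$ with the other variables frozen, controls $\mu_j$ in $L^{d/2}((w_jw_d)^{1/2})$.

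Fix a point at which these quantities are finite. Write $a_k=(a_k^1,\ldots,a_k^{d-1})$ and $P(z)=z^1\cdots z^{d-1}$. Define
$$
\Xi_{s,t}=P(a_s)(b_t-b_s)+\sum_{j<d}\partial_jP(a_s)\Pi_{s,t}^j.
$$
Then $|\Xi_{s,t}|\le\Gamma$ and $\Xi_{k,k+1}=P(a_k)\Delta b_k$. By \eqref{eq:chen},
\begin{align*}
\Xi_{s,u}+\Xi_{u,t}-\Xi_{s,t}={}&\Big(P(a_u)-P(a_s)-\sum_j\partial_jP(a_s)(a_u^j-a_s^j)\Big)(b_t-b_u)\\
&+\sum_j\big(\partial_jP(a_u)-\partial_jP(a_s)\big)\Pi_{u,t}^j.
\end{align*}
With the convention $0/0=0$, the function
$$
\Omega(s,t)=\frac{V^q(b;[s,t])^q}{\lambda_d^q}+\sum_{j<d}\Big(\frac{V^q(a^j;[s,t])^q}{\lambda_j^q}+\frac{V^{q/2}(\Pi^j;[s,t])^{q/2}}{\mu_j^{q/2}}\Big)
$$
is superadditive and at most $2d$. Taylor's formula gives
$$
|\Xi_{s,u}+\Xi_{u,t}-\Xi_{s,t}|\lesssim\Gamma\,\Omega(s,t)^{3/q}.
$$
Since $3/q>1$, Lemma \ref{lem:sew} with the partition into unit steps proves \eqref{eq:pointwise}.
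\end{proof}

\section{Weighted and quasi--Banach estimates for multipliers}\label{sec:mult}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:extra} we may assume that $p_j=d$ for all $j$, so that $r=1$. By monotone convergence, we may restrict the supremum in $T_m^*$ to $-N\le s<t\le N$. We first separate the variables. Then we compare the resulting sums with averages of the model, using a summation by parts as in \cite{Ko}.

\subsubsection*{Separation of variables}
Split $\psi=\sum_j\psi^j$ smoothly, so that $\xi_j\ne0$ on the support of $\psi^j$. By symmetry it is enough to treat $\psi^d$. Choose $\chi_j\in C_c^\infty(\R^{n_j})$ equal to $1$ on the $j$th projection of the support of $\psi^d$. We can arrange that $\chi_j(0)=1$ for $j<d$ and that $\chi_d$ vanishes near $0$. A Fourier series on a cube of large side length $R$ gives
$$
m(2^k\xi)\psi^d(\xi)=\sum_{\nu\in\Z^n}c_{k,\nu}\prod_{j=1}^d\chi_j(\xi_j)e^{2\pi i\nu_j\cdot\xi_j/R},
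$$
where $\sup_k|c_{k,\nu}|$ decays faster than any power of $|\nu|$.

Fix $\nu$, and let $\varphi^j$ be the inverse Fourier transform of the $j$th factor. Then $\int\varphi^j=1$ for $j<d$ and $\int\varphi^d=0$. Write $P_k^jf=\varphi_k^j*_jf$. It suffices to estimate
\begin{equation}\label{eq:smooth}
\sup_{s<t}\Big|\sum_{s\le k<t}c_kP_k^df_d\prod_{j<d}P_k^jf_j\Big|
\end{equation}
in $L^1(w)$, for finitely supported $|c_k|\le1$, with a bound polynomial in $|\nu|$. The constants below depend on finitely many Schwartz seminorms of the $\varphi^j$, and are of this form.

\subsubsection*{Random grids}
Choose independent random dyadic grids in the spaces $\R^{n_j}$, as in \cite{LMV}. The level $k$ cubes of such a grid are the standard ones translated by a uniformly distributed vector in $[0,2^{-k})^{n_j}$. Consequently, the expectation $\Lambda_k^j=\E_\omega E_k^{j,\omega}$ is convolution in $x_j$ with $2^{kn_j}\Lambda(2^k\cdot)$, where
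$$
\Lambda(z)=\prod_l(1-|z_l|)_+.
$$
This kernel is Lipschitz, has compact support and has integral one. So Lemma \ref{lem:std}(4) applies to $P_k^d$, and for $j<d$ to $P_k^j-\Lambda_k^j$ and $\Lambda_{k+1}^j-\Lambda_k^j$.

In \eqref{eq:smooth} we replace $P_k^j$ by $\Lambda_k^j$, one index $j<d$ at a time. Each error is dominated by
$$
\Big(\sum_k|P_k^df_d|^2\Big)^{1/2}\Big(\sum_k|(P_k^j-\Lambda_k^j)f_j|^2\Big)^{1/2}\prod_{l<d,\,l\ne j}M^lf_l,
$$
which satisfies the required estimate by H\"older's inequality. Setting $\Phi_k=\prod_{j<d}\Lambda_k^jf_j$, we are left with the sums $\sum_{s\le k<t}c_kP_k^df_d\,\Phi_k$.

\subsubsection*{Summation by parts}
Define
$$
g=\sum_lc_lP_l^df_d,\qquad h_k=\sum_{l<k}c_lP_l^df_d-\Lambda_k^dg.
$$
Lemma \ref{lem:std} gives $\|g\|_{L^d(w_d)}\lesssim\|f_d\|_{L^d(w_d)}$.

Write $P_l^d=P_l^d\widetilde P_l$. Here $\widetilde P_l$ is convolution in $x_d$ with the $l$th dilate of a Schwartz function whose Fourier transform vanishes near $0$ and equals $1$ on the support of $\chi_d$. For $l<k$, the smoothness of $\varphi^d$ bounds the kernel of $(I-\Lambda_k^d)P_l^d$ by
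$$
C\,2^{-|k-l|}\,2^{in_d}(1+2^i|z|)^{-n_d-1},\qquad i=\min(k,l).
$$
For $l\ge k$, the same bound holds for the kernel of $\Lambda_k^dP_l^d$, since $\int\varphi^d=0$ and $\Lambda$ is Lipschitz with compact support. Therefore
$$
|h_k|\lesssim\sum_l2^{-|k-l|}M^d\widetilde P_lf_d,
$$
and Lemma \ref{lem:std} gives
$$
\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_{L^d(w_d)}\lesssim\|f_d\|_{L^d(w_d)}.
$$

We have $c_kP_k^df_d=\Delta h_k+(\Lambda_{k+1}^d-\Lambda_k^d)g$. For the first term, summation by parts gives
$$
\Big|\sum_{s\le k<t}\Delta h_k\,\Phi_k\Big|\le\Big(\sum_k|h_k|^2\Big)^{1/2}\Big(2\sup_k|\Phi_k|+\Big(\sum_k|\Delta\Phi_k|^2\Big)^{1/2}\Big).
$$
This is acceptable by Lemma \ref{lem:std}, because $|\Phi_k|\lesssim\prod_{j<d}M^jf_j$ and
$$
|\Delta\Phi_k|\lesssim\sum_{j<d}|(\Lambda_{k+1}^j-\Lambda_k^j)f_j|\prod_{l<d,\,l\ne j}M^lf_l.
$$

For the second term, the independence of the grids gives the representation
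$$
\sum_{s\le k<t}(\Lambda_{k+1}^d-\Lambda_k^d)g\cdot\Phi_k=\E_\omega\sum_{s\le k<t}(E_{k+1}^{d,\omega}g-E_k^{d,\omega}g)\prod_{j<d}E_k^{j,\omega}f_j.
$$
Its supremum over $s<t$ is at most $\E_\omega U_\omega^*(f_1,\ldots,f_{d-1},g)$. Since $r=1$, we can take the expectation out of the norm. Proposition \ref{prop:multi} holds uniformly in $\omega$, and this completes the proof.
\end{proof}

\end{document}
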